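# Sturmian Hamiltonians at every coupling: Bellissard's conjecture, dimension drop and anomalous transport

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $\lambda>0$, irrational $\alpha=[0;a_1,a_2,\dots]$ and $\omega\in\mathbb R/\mathbb Z$, consider
$$(Hu)(n)=u(n+1)+u(n-1)+\lambda\,\mathbf 1_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\,u(n)$$
on $\ell^2(\mathbb Z)$. Let $\Sigma_\alpha$ be its spectrum and $\nu_\alpha$ its density of states measure. The *optimal Hölder exponent* of $\nu_\alpha$ is $\liminf_{|J|\to0}\log\nu_\alpha(J)/\log|J|$, taken over intervals $J$. Put
$$\mathcal M_p(T)=\frac2T\int_0^\infty e^{-2t/T}\sum_n|n|^p|\langle\delta_n,e^{-itH}\delta_0\rangle|^2\,dt,\qquad \tilde\alpha_u^+=\lim_{p\to\infty}\limsup_{T\to\infty}\frac{\log\mathcal M_p(T)}{p\log T}.$$
The transport exponent $\tilde\alpha_u^-$ is defined in the same way with $\liminf$. Let $G$ denote the Gauss map.

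### Previous results

For the golden mean and every $\lambda>0$, Damanik, Gorodetski and Yessen [DGY] proved that the local and global Hausdorff and box dimensions of the spectrum agree, that $\nu_\alpha$ is exact-dimensional, and that
$$\text{optimal Hölder exponent}<\dim\nu_\alpha<\dim\Sigma_\alpha<\tilde\alpha_u^-=\tilde\alpha_u^+.\tag{1}$$
The bound $\tilde\alpha_u^+<1$ was proved for $\lambda\ge8$ in [DT].

Bellissard conjectured in the 1980s that, for every $\lambda>0$, $\dim_H\Sigma_\alpha$ is constant for Lebesgue almost every $\alpha$ [DG, Conjecture 1.1]. Results on this conjecture, and extensions of (1) to other frequencies, have needed a restriction on $\lambda$.

- Damanik and Gorodetski [DG] proved the conjecture for $\lambda\ge24$, using [LQW]. In the same range, Cao and Qu [CQ] proved that almost surely the Hausdorff and box dimensions agree and $\nu_\alpha$ is exact-dimensional.
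- At large coupling, Munger [Mu] proved that $\nu_\alpha$ is almost surely not Hölder continuous, transport exponents were studied in [DGLQ], and Cao and Yu [CY] obtained strict inequalities for eventually periodic continued fractions.
- At small coupling there are results for eventually periodic [Me] and bounded [Lu] continued fractions.

Band, Beckus and Loewy [BBL] extended Raymond's combinatorial hierarchy of bands [R] to all couplings. Cao and Qu name two remaining obstacles: distortion estimates were available only at large coupling, and for $\lambda<4$ the bands may overlap. We overcome both.

### New results

**Theorem A.** *Let $\lambda>0$, and let $\alpha,\beta$ be irrationals with $G^k\alpha=G^l\beta$ for some $k,l\ge 0$. For every open set $U$ meeting $\Sigma_\alpha$,
$$\dim(\Sigma_\alpha\cap U)=\dim\Sigma_\beta,$$
where $\dim$ is the Hausdorff, lower box or upper box dimension.*

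**Theorem B.** *Let $\lambda>0$. Let $\mathbb P$ be an ergodic $G$-invariant probability measure on the irrationals with $\int\log a_1\,d\mathbb P<\infty$. There are constants
$$0\le\gamma\le d\le D\le\tau<1,\qquad d>0,$$
such that for $\mathbb P$-almost every $\alpha$:*

1. *$\dim_H(\Sigma_\alpha\cap U)=\dim_B(\Sigma_\alpha\cap U)=D$ for every open $U$ meeting $\Sigma_\alpha$.*
2. *$\nu_\alpha$ is exact-dimensional, of dimension $d$.*
3. *The optimal Hölder exponent is $\gamma$. It is positive if and only if $\int a_1\,d\mathbb P<\infty$.*
4. *$\tilde\alpha_u^-=\tilde\alpha_u^+=\tau$ for every phase $\omega$.*

*If $a_1$ is not essentially bounded, or if the golden mean lies in the support of $\mathbb P$, then $\gamma<d<D<\tau$.*

Formulas for the constants are given in (12). Taking for $\mathbb P$ the Gauss measure, and then the point mass at the golden mean, gives the following.

**Corollary.** *Bellissard's conjecture is true. For every $\lambda>0$ and Lebesgue almost every $\alpha$, statements 1–4 hold with constants depending only on $\lambda$, and
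$$0=\gamma<d<D<\tau<1.$$
The Fibonacci Hamiltonian satisfies $\tilde\alpha_u^\pm<1$ for every $\lambda>0$.*

The null set may depend on $\lambda$. The main new ingredient is Lemma 1. It solves the trace recursion for the *middle* trace in terms of its two neighbours, and shows that the resulting map is a contraction with ratio $(1+\lambda^2/4)^{-1/2}$, whatever the partial quotients are.

The symbolic coding is Raymond's, and its subdivision into steps follows [FLW]. The use of a random pressure function follows [CQ]. The link between the longest band and transport comes from [DGY, DGLQ].

Throughout, $\kappa=\lambda/2$ and $\varrho=(1+\kappa^2)^{-1/2}<1$. In Sections 3 and 4, the constants $c,C$ and those implicit in $\asymp$ depend only on $\lambda$.

## 2. Standard facts

Let $p_k/q_k$ be the convergents of $\alpha$. Put $\mathbf v_k=(q_k,p_k)$, with $\mathbf v_{-1}=(0,1)$ and $\mathbf v_0=(1,0)$, and put $\alpha_k=G^k\alpha$. Set
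$$M_{-1}=\begin{pmatrix}1&-\lambda\\0&1\end{pmatrix},\qquad M_0=\begin{pmatrix}E&-1\\1&0\end{pmatrix},\qquad M_{k+1}=M_{k-1}M_k^{a_{k+1}}.$$

By Nielsen's theorem, a primitive vector $\mathbf v\in\mathbb Z^2$ determines one conjugacy class of primitive elements of the free group on $M_0,M_{-1}$, and bases of $\mathbb Z^2$ lift to bases of that group. Let $X_{\mathbf v}(E)=X_{-\mathbf v}(E)$ be the half-trace of this class. For a basis $(\mathbf w,\mathbf v)$, put $\Delta(\mathbf w,\mathbf v)=X_{\mathbf w+\mathbf v}-X_{\mathbf w}X_{\mathbf v}$. The trace recursion and the Fricke–Vogt invariant read
$$X_{\mathbf w+\mathbf v}+X_{\mathbf w-\mathbf v}=2X_{\mathbf w}X_{\mathbf v},\qquad \Delta(\mathbf w,\mathbf v)^2=(1-X_{\mathbf w}^2)(1-X_{\mathbf v}^2)+\kappa^2.\tag{2}$$
In particular, $\Delta(-\mathbf w,\mathbf v)=-\Delta(\mathbf w,\mathbf v)$.

For $k\ge1$, $M_k$ is the transfer matrix over the sites $1,\dots,q_k$ at phase $0$. Repeating this block of the potential gives a periodic operator $H_k$ with spectrum $\sigma_k=\{E\in\mathbb R:|X_{\mathbf v_k}(E)|\le1\}$. Its density of states $\nu_k$ gives mass $1/q_k$ to each of its $q_k$ bands, and $\nu_k\to\nu_\alpha$ weakly. By [BIST] (see also [DGLQ, §2]),
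$$\Sigma_\alpha=\bigcap_k(\sigma_k\cup\sigma_{k+1}),\qquad \operatorname{Leb}(\Sigma_\alpha)=0.\tag{3}$$

We also use a standard property of Sturmian words.

**(W)** For large $k$ and every $\omega$, each block of at most $q_k-1$ consecutive values of the potential of $H$ occurs in the potential of $H_k$.

Indeed, the periodic word has $q_k$ distinct factors of length $q_k-1$. They all occur in the Sturmian word, which has exactly $q_k$ factors of that length.

## 3. The contraction

For $u\in[-1,1]$ and $\theta\in[0,\pi]$, write
$$s=\sin\theta,\qquad r=\sqrt{s^2+\kappa^2},\qquad \psi(u,\theta)=\arcsin(us/r).$$
The function $\psi$ is smooth, since $s/r\le\varrho$. The *hyperbolic metric* on $(-1,1)$ is $|du|/(1-u^2)$. In the variable $u=\cos\theta$ it is $|d\theta|/\sin\theta$.

**Lemma 1.** *Let $1\le m<n$ be integers and $u_1,u_2\in[-1,1]$. The equation
$$\Phi(\theta):=n\theta+\psi(u_1,\theta)+\psi(u_2,\theta)=m\pi\tag{4}$$
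has a unique solution $\theta\in(0,\pi)$. The function $F=F_{n,m}(u_1,u_2)=\cos\theta$ is smooth, and the numbers $A_i=(1-u_i^2)\,\partial_iF/(1-F^2)$ satisfy
$$A_i\ge0,\qquad A_1+A_2\le\varrho.\tag{5}$$
With $b=n^{-1}\sin^2(m\pi/n)$, we have
$$\Phi'(\theta)\asymp n,\qquad \partial_iF\asymp b,\qquad |F-\cos(m\pi/n)|\le Cb.\tag{6}$$
The range of $F$ has hyperbolic diameter at most $C$.*

*Proof.* Put $\psi_i=\psi(u_i,\theta)$ and
$$Q_i=r\cos\psi_i=\sqrt{(1-u_i^2)s^2+\kappa^2}.$$
We claim that at every solution of (4),
$$s\,\Phi'(\theta)\ge\cos\psi_1+\cos\psi_2.\tag{7}$$
By the symmetry $(\theta,u_i,m)\mapsto(\pi-\theta,-u_i,n-m)$, we may assume $\theta\le\pi/2$. Let $\phi_i=\pi/2-\psi_i\in(0,\pi)$. Equation (4) gives $\phi_1+\phi_2\le n\theta$. Since $rQ_i\ge\kappa^2$,
$$s\,\partial_\theta\psi_i=\frac{\kappa^2}{rQ_i}\cos\theta\,\sin\psi_i\ge-(\phi_i-\pi/2)_+\cos\theta.$$
Let $\phi_i^*=\min(\phi_i,\pi/2)$. Concavity of the sine gives
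$$\cos\psi_i=\sin\phi_i\le\sin\phi_i^*\le s+(\phi_i^*-\theta)\cos\theta.$$
Hence $\cos\psi_i-s\,\partial_\theta\psi_i\le s+(\phi_i-\theta)\cos\theta$. The sum over $i=1,2$ is at most $2s+(n-2)\theta\cos\theta\le ns$. This proves (7).

We have $\Phi(0)=0$ and $\Phi(\pi)=n\pi$, and $\Phi'>0$ at each solution. So the solution exists, is unique, and is smooth in $(u_1,u_2)$. Implicit differentiation gives
$$\partial_iF=\frac{s^2}{Q_i\Phi'},\qquad A_i=\frac{1-u_i^2}{Q_i\Phi'}.\tag{8}$$
Now $s\sqrt{1-u_i^2}/Q_i\le\varrho$ and $\sqrt{1-u_i^2}\le\cos\psi_i$. Thus $A_i\le\varrho\cos\psi_i/(s\Phi')$, and (7) gives (5).

The function $\Phi'-n$ is bounded, and (7) gives $\Phi'\ge2\kappa\varrho$. So $\Phi'\asymp n$. Finally,
$$|\theta-m\pi/n|\le\frac2n\arctan\frac s\kappa\le\min\Big(\frac{(1-c)\pi}{n},\frac{2s}{\kappa n}\Big).$$
The first bound gives $s\asymp\sin(m\pi/n)$. The remaining assertions follow from the second bound and (8). ∎

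A *step* is a triple $(n,m,\eta)$ with $1\le m<n$ and $\eta=\pm1$. Let $\mathcal G$ consist of the constant function $1$ and all smooth $g:[-1,1]\to(-1,1)$ with $g'>0$ and
$$g^\sharp(t):=\frac{(1-t^2)g'(t)}{1-g(t)^2}\le\varrho.$$
Set $1^\sharp=0$.

Given a step, $g\in\mathcal G$ and $t\in[-1,1]$, the map $x\mapsto F_{n,m}(-\eta g(x),t)$ is a hyperbolic contraction of $(-1,1)$, by (5). Call its fixed point $x=\hat g(t)$. Then
$$\hat g'(t)=\frac{\partial_2F}{1+\eta A_1g^\sharp(x)}\asymp b,\qquad \hat g^\sharp(t)=\frac{A_2}{1+\eta A_1g^\sharp(x)}\le\frac{\varrho-A_1}{1-A_1}\le\varrho.\tag{9}$$
Thus $\hat g\in\mathcal G$.

For a sequence $S$ of steps $(n_j,m_j,\eta_j)$, $0\le j<N$, put $g_0=g$ and $g_{j+1}=\hat g_j$, using the $j$th step. Define
$$f_{S,g}=g_1\circ\dots\circ g_N,\qquad \ell(S)=\tfrac12\big|f_{S,1}([-1,1])\big|.$$

**Lemma 2 (uniform distortion).** *For all $S,S'$, all $g\in\mathcal G$ and all $t\in[-1,1]$,
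$$f_{S,g}'(t)\asymp\ell(S),\qquad \ell(SS')\asymp\ell(S)\ell(S'),\qquad \prod_{j<N}(c\,n_j^{-3})\le\ell(S)\le C\varrho^N.$$*

*Proof.* Put $\xi_N=t$ and $\xi_{j-1}=g_j(\xi_j)$ for $0\le j\le N$. Then
$$\xi_j=\cos\theta_j=F_{n_j,m_j}(-\eta_j\xi_{j-1},\xi_{j+1}),\qquad 0\le j<N.\tag{10}$$
Take a second pair $(\tilde g,\tilde t)$, and let $d_j$ be the hyperbolic distance between $\xi_j$ and $\tilde\xi_j$. Lemma 1 gives $d_j\le C$ for $0\le j<N$, and $d_j\le\varrho\max(d_{j-1},d_{j+1})$ for $1\le j\le N-2$. Hence $d_j\le C\epsilon_j$, where $\epsilon_j=\varrho^{\min(j,N-j)}$.

The two values of each of $\xi_{j\pm1}$, $\theta_j$ and $\log\sin\theta_j$ therefore differ by $O(\epsilon_j)$. The functions $Q_i$ and $\Phi'-n$ are smooth on $[-1,1]^2\times[0,\pi]$ and do not depend on the step. Also $Q_i\ge\kappa$, and $\Phi'\ge c$ at solutions. By (8), the two values of each of $\log\partial_2F$, $A_1$, $A_2$ at step $j$ differ by $O(\epsilon_j)$.

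The map $z\mapsto A_2/(1+\eta A_1z)$ sends the unit disc into $\{|z|\le\varrho\}$. By the Schwarz–Pick lemma it contracts hyperbolic distance by the factor $\varrho$. By (9), the hyperbolic distances $d'_j$ between $g_j^\sharp(\xi_j)$ and $\tilde g_j^\sharp(\tilde\xi_j)$ satisfy $d'_0\le C$ and $d'_{j+1}\le\varrho d'_j+C\epsilon_j$. So $\sum d'_j\le C$.

The chain rule and (9) now give
$$|\log f'_{S,g}(t)-\log f'_{S,\tilde g}(\tilde t)|\le C\sum_j(\epsilon_j+d'_j)\le C.$$
This proves the first assertion. The second follows from $f_{SS',1}=f_{S,1}\circ f_{S',g_N}$. The lower bound on $\ell$ follows from (9). For the upper bound, $g_N$ has range of bounded hyperbolic diameter, and $g_1,\dots,g_{N-1}$ contract by $\varrho$. ∎

## 4. The bands

### Chains

A *root* is one of the following two bases $(\mathbf w_{-1},\mathbf w_0)$, with an associated number $E_0$:
$$(\mathbf v_{-1},\mathbf v_0),\ E_0=0;\qquad\qquad(\mathbf v_{-1},\mathbf v_0+\mathbf v_{-1}),\ E_0=\lambda.$$
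A *chain* is a root followed by a sequence $S$ of $N\ge0$ steps. Its vectors are $\mathbf w_{j+1}=n_j\mathbf w_j+\eta_j\mathbf w_{j-1}$. Consecutive vectors form a basis, and their first coordinates increase strictly.

The *interval* of the chain is the image of $[-1,1]$ under the increasing parametrization $E(t)=E_0+2f_{S,1}(t)$. It has length $4\ell(S)$. Extending the chain gives a subinterval.

**Lemma 3.** *For each chain, $X_{\mathbf w_N}(E(t))=\pm t$, with a fixed sign. Two chains with the same last vector and the same interval are equal.*

*Proof.* Let $\xi_j$ be as in (10), with $\xi_{-1}=1$. We find signs $\zeta_j$, independent of $t$, such that at $E=E(t)$,
$$\xi_j=\zeta_jX_{\mathbf w_j},\qquad \zeta_{j-1}\zeta_j\Delta(\mathbf w_{j-1},\mathbf w_j)<0.$$
Since $X_{(0,1)}=1$ and $X_{(1,p)}=(E-p\lambda)/2$, both roots have $\Delta=-\kappa$. So we can take $\zeta_{-1}=\zeta_0=1$.

Suppose the claim holds up to $j<N$. Use the notation of Lemma 1 for step $j$, with $u_1=-\eta\xi_{j-1}$ and $u_2=\xi_{j+1}$. Put
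$$y_l=\zeta_{j-1}\zeta_j^{\,l}X_{\eta\mathbf w_{j-1}+l\mathbf w_j}.$$
By (2), $y_{l+1}+y_{l-1}=2y_l\cos\theta$, $y_0=\xi_{j-1}$ and $y_1-y_0\cos\theta=-\eta Q_1$. Therefore
$$y_l=-\eta\,\frac rs\sin(l\theta+\psi_1),\qquad y_{l+1}-y_l\cos\theta=-\eta\,r\cos(l\theta+\psi_1).$$
Since $n\theta+\psi_1=m\pi-\psi_2$, we obtain
$$y_n=\eta(-1)^m\xi_{j+1},\qquad y_{n+1}-y_n\cos\theta=-\eta(-1)^mQ_2.$$
Thus $\zeta_{j+1}=\eta(-1)^m\zeta_{j-1}\zeta_j^{\,n}$ works. This proves the first assertion.

For the second, let $\mathbf v$ be the common last vector and $I$ the common interval. We use induction on the first coordinate $q$ of $\mathbf v$. If $q=1$, both chains are the same root.

If $q\ge2$, exactly two vectors with first coordinate in $(0,q)$ form a basis with $\mathbf v$. They have the form $\mathbf w$ and $\mathbf v-\mathbf w$. Suppose the chains have different penultimate vectors. Then $|X_{\mathbf w}|,|X_{\mathbf v-\mathbf w}|\le1$ on $I$. By (2),
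$$\Delta(\mathbf w,\mathbf v-\mathbf w)=X_{\mathbf v}-X_{\mathbf w}X_{\mathbf v-\mathbf w}$$
has no zero on $I$. But it is nonnegative where $X_{\mathbf v}=1$ and nonpositive where $X_{\mathbf v}=-1$, a contradiction.

So the penultimate vectors agree. The two preceding intervals contain $I$, and the same polynomial maps both monotonically onto $[-1,1]$. They are therefore equal, and by induction so are the preceding chains. Now $\mathbf v$ determines the last $n$ and $\eta$. The sign in $\xi_N=\pm X_{\mathbf v}$ is determined because $\xi_N$ increases with $E$. Equation (4) then determines $m$. ∎

### Words

At level $k$ there are three *types*, corresponding to the bases
$$\mathrm I:(\mathbf v_{k-1},\mathbf v_k+\mathbf v_{k-1}),\qquad \mathrm{II}:(\mathbf v_k-\mathbf v_{k-1},\mathbf v_k),\qquad \mathrm{III}:(\mathbf v_{k-1},\mathbf v_k).$$
With $a=a_{k+1}$, the following *edges* take bases of level $k$ to bases of level $k+1$. There is one edge for each allowed value of $m$.

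| Edge | Steps | Number of edges |
|---|---|---|
| I → II | $(2,1,-1)$, repeated $a-1$ times | $1$ |
| II → I | $(a+2,m,-1)$ | $a+1$ |
| II → III | $(a+1,m,-1)$ | $a$ |
| III → I | $(a+1,m,+1)$ | $a$ |
| III → III | $(a,m,+1)$ | $a-1$ |

A *path* $y$ is a sequence of consecutive edges, and $\ell(y)$ is the value of $\ell$ on its sequence of steps. A path of $k$ edges has at least $\lfloor k/2\rfloor$ steps, so $\ell(y)\le C\varrho^{k/2}$. The first four rows of the table give:

**(C)** Over any five consecutive partial quotients, there is a path from any type to any type.

A *word* is a root, that is, type I or III at level $0$, followed by a path. Let $W_k$ be the set of words ending at level $k$. Each word $w$ is a chain, with an interval $I_w$ of length $4\ell(w)$. Its type is the type at which it ends.

Take any set of words of level $k$. Let $(i_n,ii_n,iii_n)$ count its descendants of each type at level $n\ge k$. Put $S_n=ii_n+iii_n$ and $S_{k-1}=i_k-iii_k$. The table gives
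$$i_{n+1}-iii_{n+1}=S_n,\qquad S_{n+1}=a_{n+1}S_n+S_{n-1}.$$
Starting from both roots gives $S_n=q_n$ and $q_n\le\#W_n\le3q_n$.

By Lemma 3, the words of types II and III in $W_k$ therefore give exactly the $q_k$ bands of $\sigma_k$. Those of type I give distinct bands of $X_{\mathbf v_k+\mathbf v_{k-1}}$. This recovers the part of [BBL] that we need.

For an infinite word $x$ with prefixes $x|k$, let $\pi(x)$ be the point of $\bigcap_kI_{x|k}$. Type I never occurs twice in succession. So (3) and König's lemma show that the range of $\pi$ is
$$\Sigma_\alpha=\bigcap_k\bigcup_{w\in W_k}I_w.$$

**Lemma 4 (overlaps).**

*(a) An interval $J$ meets at most four intervals of level $k$ that are longer than $J$. If $|J|=r<1/2$, then $J$ meets $I_w$ for at most $C\log(1/r)$ words $w$ with $\ell(w)>r$.*

*(b) For $k\ge2$, each interval of level $k$ meets at most $C$ intervals of level $k$.*

*Proof.* The intervals of level $k$ form two families, each with disjoint interiors. Words with $\ell(w)>r$ have level $O(\log(1/r))$. This proves (a).

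For (b), let $n(J)$ and $n'(J)$ count the zeros of $X_{\mathbf v_k}$ and $X_{\mathbf v_k+\mathbf v_{k-1}}$ in an interval $J$. These zeros are the eigenvalues of Floquet matrices. Up to perturbations of bounded rank, the matrices are $B_k$ and $B_k\oplus B_{k-1}$, where $B_k$ is the restriction of the phase-zero operator to $[1,q_k]$. Moreover, $B_{k-1}$ is a direct summand of a rank-two perturbation of $B_k$. Hence
$$n(J)-C\le n'(J)\le2n(J)+C.$$
For $J=I_w$, one of the two counts equals $1$, so both are bounded. An interval of level $k$ meeting $I_w$ either contains an endpoint of $I_w$ or contributes a zero inside it. ∎

### The density of states

Let $R_k=(\alpha_k,1,1-\alpha_k)$, indexed by the types I, II, III. The recursion for $S_n$ gives
$$\frac{S_n}{q_n}\longrightarrow\frac{S_k+\alpha_kS_{k-1}}{q_k+\alpha_kq_{k-1}}.$$
So the uniform distributions on words of types II and III at level $n$ converge to a measure $\mu$ on infinite words. For $w\in W_k$ of type $t$, its cylinder has mass
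$$\mu[w]=\frac{R_k(t)}{q_k+\alpha_kq_{k-1}}=\alpha_0\cdots\alpha_{k-1}R_k(t).\tag{11}$$
Since $\nu_n\to\nu_\alpha$ and the intervals shrink uniformly, $\nu_\alpha=\pi_*\mu$. Note that
$$\frac1{\max(a_{k+1},a_{k+2})+2}\le R_k(t)\le1.$$

## 5. Proof of Theorem A

Suppose $G^k\alpha=G^l\beta$. Let $u\in W_k(\alpha)$ and $\tilde u\in W_l(\beta)$ have the same type, so that they have the same infinite continuations $x$.

*Claim.* If $J$ is an interval of small length $r$, then $\{\pi(\tilde ux):\pi(ux)\in J\}$ is covered by $C\log(1/r)$ intervals of length $Cr$. Here $C$ may depend on $u$ and $\tilde u$.

For each such $x$, let $y$ be its longest prefix with $\ell(uy)>r$. By Lemma 4(a), there are $O(\log(1/r))$ possibilities for $y$. Suppose $x,x'$ give the same $y$, and let $e,e'$ be their next edges. Then $\ell(uye),\ell(uye')\le r$.

If $uy$ has type I, then $e=e'$. Both $\pi(\tilde ux)$ and $\pi(\tilde ux')$ lie in $I_{\tilde uye}$, which has length $O(r)$.

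Otherwise $e$ is a single step $(n,m,\eta)$. Put $t_e=\cos(m\pi/n)$, and define $t_{e'}$ likewise. Let $E(\cdot)$ and $\tilde E(\cdot)$ parametrize $I_{uy}$ and $I_{\tilde uy}$. By Lemma 2, both have derivative $\asymp\ell(uy)$. By (6) and (9),
$$|\pi(ux)-E(t_e)|+|\pi(\tilde ux)-\tilde E(t_e)|\le C\ell(uy)\ell(e)\le Cr,$$
and the same holds for $x'$ and $e'$. Since $\pi(ux),\pi(ux')\in J$, we get $\ell(uy)|t_e-t_{e'}|\le Cr$. Hence $|\pi(\tilde ux)-\pi(\tilde ux')|\le Cr$. This proves the claim.

Now choose a word $u_0$ for $\alpha$ with $I_{u_0}\subset U$. Increase $k$ and $l$ by the same amount until, by (C), $u_0$ has descendants of every type at level $k$. Match each of the finitely many $\tilde u\in W_l(\beta)$ with such a descendant.

The claim turns any cover of $\Sigma_\alpha\cap U$ by small intervals into a cover of $\Sigma_\beta$, with only a logarithmic loss. So, for each of the three dimensions,
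$$\dim\Sigma_\beta\le\dim(\Sigma_\alpha\cap U)\le\dim\Sigma_\alpha.$$
Interchanging $\alpha$ and $\beta$ gives equality. ∎

## 6. Growth rates

Fix $\mathbb P$ as in Theorem B. By the ergodic theorem, almost surely every finite block of partial quotients occurs with its expected frequency, $\log a_k=o(k)$, and
$$\frac1k\log q_k\to h:=-\int\log\alpha\,d\mathbb P\in(0,\infty).$$
By (11), $\mu[w]=e^{-hk+o(k)}$ uniformly over $W_k$, and $\mu[w]\le1/q_k$. Put
$$Z_k(s)=\sum_{w\in W_k}\ell(w)^s,\qquad \ell_k^{\max}=\max_{W_k}\ell,\qquad \ell_k^{\min}=\min_{W_k}\ell.$$

**Lemma 5.** *There are constants $0<\chi_-\le\chi\le\chi_+\le\infty$, with $\chi<\infty$, and a function $P$ on $[0,\infty)$, such that for almost every $\alpha$,
$$\tfrac1k\log Z_k(s)\to P(s),\qquad -\tfrac1k\log\ell_k^{\max}\to\chi_-,\qquad -\tfrac1k\log\ell_k^{\min}\to\chi_+,$$
and $-\frac1k\log\ell(x|k)\to\chi$ for $\mu$-almost every $x$. We have $\chi_+<\infty$ if and only if $\int a_1\,d\mathbb P<\infty$. The function $P$ is convex and strictly decreasing, and
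$$h-s\chi\le P(s)\le h-s\chi_-.$$*

*Proof.* First allow paths to start at any type. By Lemma 2, the sum of $\ell^s$, the maximum of $\ell$ and the maximum of $1/\ell$ are submultiplicative up to a constant. Kingman's theorem gives almost surely constant growth rates for the first two. It does so for the third, with a finite rate, if $\int a_1\,d\mathbb P<\infty$. By (C), requiring paths to start at a root does not change these rates. The bound $\ell\le C\varrho^{k/2}$ gives $\chi_->0$.

From each root there is a word that reaches type I within one edge and then alternates between I and II. One of these two words has at least $\frac12\sum_{j\le k}(a_j-1)$ steps up to level $k$. So $\chi_+=\infty$ if $\int a_1\,d\mathbb P=\infty$.

We next construct $\chi$. By (11), $\mu$ is a Markov chain in which an edge $t\to t'$ leaving level $k$ has probability $\alpha_kR_{k+1}(t')/R_k(t)$. Extend $(a_k)$ to a two-sided stationary ergodic sequence. Put
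$$b_k=[0;a_k,a_{k-1},\dots],\qquad L_k=(1,b_k,1-b_k).$$
If $\mathsf A(a)$ is the matrix of edge numbers in the table, then $L_k\mathsf A(a_{k+1})=L_{k+1}/b_{k+1}$. Hence the transition from level $k$ carries the probability vector
$$\mathsf p_k(t)=\frac{L_k(t)R_k(t)}{1+\alpha_kb_k}$$
to $\mathsf p_{k+1}$. If we start the chain with $\mathsf p_0$, the joint process of partial quotients and edges is stationary.

For its first edge $e$, we have $-\log\ell(e)\le C+3\log a_1$ unless $e$ is I → II. In that case $-\log\ell(e)\le Ca_1$, and this case has conditional probability $\mathsf p_0(\mathrm I)\le1/a_1$. So $\log\ell(e)$ is integrable. Kingman's theorem gives a finite, shift-invariant limit of $-\frac1k\log\ell(x|k)$. By Lemma 2, the limit depends on $x$ only through its tail.

Given the partial quotients, the chain has trivial tail. Indeed, whenever $a_{k+1},\dots,a_{k+7}\le K$, property (C) bounds all five-edge transition probabilities between types from below by some $c(K)>0$. For large $K$ this happens infinitely often. Thus copies started from any two types at any level can be coupled to agree eventually.

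The limit is therefore a function of the partial quotients alone, and by ergodicity it is a constant $\chi$. Since $\mathsf p_0>0$, the same limit holds $\mu$-almost everywhere. Clearly $\chi_-\le\chi\le\chi_+$.

For large $k$, the words with $\ell(w)\ge e^{-(\chi+\varepsilon)k}$ have total mass at least $1/2$. There are thus at least $q_k/2$ of them, which gives $P(s)\ge h-s\chi$. Finally, $P(0)=h$, $P(s+s')\le P(s)-s'\chi_-$ for $s'\ge0$, and $P$ is a limit of convex functions. Convergence for rational $s$ extends to all $s$ by monotonicity. ∎

Define
$$\gamma=\frac h{\chi_+},\qquad d=\frac h\chi,\qquad P(D)=0,\qquad \tau=\frac h{\chi_-}.\tag{12}$$
By Lemma 5, $D$ is well defined, $d>0$, and $\gamma\le d\le D\le\tau$. From now on $\alpha$ is a fixed typical frequency, and constants may depend on it.

## 7. Dimensions and the Hölder exponent

**Upper box dimension.** If $s>D$, then $\sum_kZ_k(s)<\infty$. So at most $Cr^{-s}$ words have $\ell(w)>r$. Each has level $k=O(\log(1/r))$, and hence at most $2a_{k+1}+1=r^{-o(1)}$ children. The children with $\ell\le r$ cover $\Sigma_\alpha$. Thus $\overline{\dim}_B\Sigma_\alpha\le D$.

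**Hausdorff dimension.** Fix $0<s<D$, $\varepsilon>0$, and a block of five partial quotients with positive probability. Choose levels $k_i$ at which this block begins, with $k_{i+1}/k_i\to1+\varepsilon$. Put $l_i=k_{i+1}-k_i$.

Consider all paths from level $k_i+5$ to level $k_{i+1}$. By Lemma 2, their sum of $\ell^s$ is at least
$$cZ_{k_{i+1}}(s)/Z_{k_i+5}(s)=e^{(P(s)+o(1))l_i}.$$
By (C), their number is at most $\#W_{k_{i+1}}/\#W_{k_i}=e^{(h+o(1))l_i}$. Discard those with $\ell<e^{-hl_i/s}$. This removes at most $e^{o(l_i)}$ from the sum. Since $P(s)>0$, the remaining sum $Y_i$ tends to infinity. We may assume that every $Y_i$ is positive.

Fix a word of level $k_1$. Independently for each $i$, choose a remaining path $y_i$ with probability $\ell(y_i)^s/Y_i$. Join these pieces using (C). The joining paths come from a fixed finite set. We obtain a measure $\mu'$ on infinite words, and Lemma 2 gives, on its support and for large $i$,
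$$\mu'[x|k_i]\le\frac{C^i\,\ell(x|k_i)^s}{Y_1\cdots Y_{i-1}}\le\ell(x|k_i)^s,\qquad \ell(x|k_{i+1})\ge\ell(x|k_i)^{1+K\varepsilon},$$
where $K=2h/(s\chi_-)$.

Let $J$ have small length $r$. For $x$ in the support with $\pi(x)\in J$, take the last $i$ with $\ell(x|k_i)>r$. Then $\ell(x|k_i)\le r^{1/(1+K\varepsilon)}$. By Lemma 4(a),
$$\pi_*\mu'(J)\le C\log(1/r)\,r^{s/(1+K\varepsilon)}.$$
Apply the mass distribution principle and let $\varepsilon\to0$, $s\to D$. This gives $\dim_H\Sigma_\alpha\ge D$. Together with Theorem A, statement 1 follows.

**Exact dimensionality.** The ball of radius $4\ell(x|k)$ about $\pi(x)$ has measure at least $\mu[x|k]$. So the upper local dimension of $\nu_\alpha$ is at most $h/\chi$ almost everywhere.

By Egorov's theorem, choose a set $\Omega'$ with $\mu(\Omega')>1-\varepsilon$ on which $-\frac1k\log\ell(x|k)\to\chi$ uniformly. Put $\nu'=\pi_*(\mu|_{\Omega'})$. If $|J|=r$ is small and $k=\lfloor\log(1/r)/(\chi+\varepsilon)\rfloor$, Lemma 4(a) gives $\nu'(J)\le4/q_k$.

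Since $\nu'\le\nu_\alpha$, the differentiation theorem shows that $\nu'(B(E,r))/\nu_\alpha(B(E,r))$ has a positive limit for $\nu'$-almost every $E$. So the lower local dimension of $\nu_\alpha$ is at least $h/(\chi+\varepsilon)$ on a set of measure at least $1-\varepsilon$. Letting $\varepsilon\to0$ proves statement 2.

**Hölder exponent.** The shortest interval of level $k$ has measure at least $e^{-hk+o(k)}$. So the exponent is at most $h/\chi_+$. Conversely, suppose $\chi_+<\infty$. For small $|J|=r$ and $k=\lfloor\log(1/r)/(\chi_++\varepsilon)\rfloor$, Lemma 4(a) gives $\nu_\alpha(J)\le4/q_k$. This proves statement 3.

## 8. Transport

Let $\Gamma_j(z)$ be the logarithm of the spectral radius of $M_j(z)$. The Thouless formula says
$$\Gamma_j(z)=q_j\int\log|z-t|\,d\nu_j(t).$$
This function is continuous, vanishes on $\sigma_j$, and is positive and harmonic elsewhere. For real $E$, Poisson's formula gives
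$$\Psi(y):=\frac{\Gamma_j(E+iy)}y=\frac1\pi\int\frac{\Gamma_j(t)\,dt}{(t-E)^2+y^2},\tag{13}$$
so $\Psi$ is decreasing. If $E$ lies in a band $I$ of $\sigma_j$ and $|X_{\mathbf v_j}(E)|\le1/2$, Lemmas 2 and 3 give
$$\Psi(0+)=\frac{|X'_{\mathbf v_j}(E)|}{\sqrt{1-X_{\mathbf v_j}(E)^2}}\asymp\frac1{|I|}.\tag{14}$$
The parent of a word of type I has type II or III. Therefore:

**(L)** For each $k$ there is $j\in\{k,k+1\}$ such that $\sigma_j$ has a band of length at least $4\ell_{k+1}^{\max}$.

### Proof that $\tau<1$

By (3), the total length of the intervals of level $k$ tends to zero. By (C) and Lemma 2, the sum of $\ell$ over all paths above $(a_6,\dots,a_k)$ also tends to zero. So, given $\varepsilon>0$, there is a block $\mathbf b$ of positive probability, of some length $L$, with this property: if $\mathbf b$ begins at level $k$ and $w\in W_k$, then the descendants of $w$ at level $k+L$ have total length at most $\varepsilon|I_w|$. Fix $\varepsilon=1/(4C_1)$, where $C_1\ge1$ is the constant in Lemma 4(b).

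Let $I$ be a band of $\sigma_j$, and let $E\in I$ be the zero of $X_{\mathbf v_j}$. For $k\le j$, put
$$r_k=\max\{|I_w|:w\in W_k,\ \operatorname{dist}(E,I_w)\le|I_w|\}\le4.$$
The condition on $w$ passes to its ancestors. So $r_k$ is nonincreasing, and $r_{k+L}\le\varepsilon r_k$ when $\mathbf b$ begins at level $k$.

Fix such a level with $2\le k\le j-L$, and let $w$ attain $r_k$. At most $C_1$ intervals of level $k$ meet $I_w$. Each lies within $2r_k$ of $E$, so by maximality each has length at most $2r_k$. Their descendants at level $k+L$ cover $\sigma_j\cap I_w$, are bounded in number, and have total length at most $r_k/2$. Hence $I_w\setminus\sigma_j$ contains an interval of length at least $cr_k$.

By Harnack's inequality, $\Gamma_j\ge c\,\Gamma_j(E+ir_k)$ on the middle third of that interval. Inserting this in (13) gives $\Psi(r_k)-\Psi(2r_k)\ge c\Psi(r_k)$. In particular,
$$\Psi(r_k)\ge(1+c)\Psi(2r_k).$$

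For some $\delta>0$ and all large $j$, there are at least $\delta j$ disjoint occurrences of $\mathbf b$ in the allowed range. The corresponding intervals $[r_k,2r_k]$ are disjoint. The Thouless formula gives $\Psi(8)\ge cq_j$. By (14),
$$|I|^{-1}\ge c\,q_j(1+c)^{\delta j}.$$
With (L), this gives $\chi_->h$, that is, $\tau<1$.

### The lower bound

Given large $T$, take the largest $k$ with $4\ell_{k+1}^{\max}\ge1/T$, and take $j$ from (L). Then $q:=q_j=T^{\tau+o(1)}$. By (13), (14) and Lemma 2, $\Gamma_j(E+i/T)\le C$ on a bounded interval of energies of length at least $c/T$. Fix $z=E+i/T$ with $E$ in that interval.

Let $N=\lfloor(q-2)/2\rfloor$. By (W), some translate $H'$ of $H_j$ has the same potential as $H$ on $[-N,N]$. Put
$$u=(H-z)^{-1}\delta_0,\qquad u'=(H'-z)^{-1}\delta_0.$$
On $n\ge0$, $u'$ is a decaying Floquet solution. Hence
$$|u'(q)|=e^{-\Gamma_j(z)}|u'(0)|\ge c\operatorname{Im}u'(0)\ge c/T.$$
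On the other hand,
$$(H'-z)(\mathbf 1_{[-N,N]}u)=\delta_0+\phi,\qquad \|\phi\|^2=\sum_{|n|\in\{N,N+1\}}|u(n)|^2.$$
Apply $(H'-z)^{-1}$ and evaluate at the site $q>N$. This gives $|u'(q)|\le T\|\phi\|$, so $\|\phi\|\ge cT^{-2}$. By Parseval's identity,
$$\mathcal M_p(T)=\frac1{\pi T}\int\sum_n|n|^p|u(n)|^2\,dE\ge cN^pT^{-6}.$$
Thus $\tilde\alpha_u^-\ge\tau$ for every $\omega$.

### The upper bound

We use the following criterion [DT, Theorem 1]. Let $M(n,z)$ be the transfer matrix of $H$ from the origin to the site $n$. Let $K\ge4$ satisfy $\sigma(H)\subset[-K+1,K-1]$, and let $0<b<1$. If, for both signs,
$$\int_{-K}^K\Big(\max_{3\le n\le T^b}\|M(\pm n,E+i/T)\|^2\Big)^{-1}dE$$
decays faster than every power of $T$, then $\tilde\alpha_u^+\le b$.

Fix a small $\varepsilon>0$. Take the least $k$ with $4\ell_k^{\max}\le1/T$, and put $j=\lceil(1+\varepsilon)k\rceil$. Then $q_j=T^{(1+\varepsilon)\tau+o(1)}$.

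For real $E$, let $y=\max(\operatorname{dist}(E,\sigma_j),1/T)$. The segment from $E+i/T$ to $E+iy$ stays at distance at least $y$ from $\sigma_j$. Harnack's inequality and the Thouless formula give
$$\Gamma_j(E+i/T)\ge c\big(\Gamma_j(E+iy)-\Gamma_j(E)\big)\ge c\,q_j\,\nu_j([E-2y,E+2y]).$$
The last interval contains an interval of level $k$, namely one containing the point of $\sigma_j$ nearest to $E$. By (C), that interval contains at least $c\,3^{(j-k)/5}$ bands of $\sigma_j$. So $\Gamma_j(E+i/T)\ge T^{c\varepsilon}$ for large $T$, uniformly in $E$.

By (W), the transfer matrix of $H$ over any $q_j-1$ consecutive sites becomes conjugate to $M_j$ after multiplication by a single one-step matrix. For $|E|\le K$, its norm is therefore at least $c\exp(T^{c\varepsilon})$. The criterion applies for every $b\in((1+\varepsilon)\tau,1)$. Letting $\varepsilon\to0$ gives $\tilde\alpha_u^+\le\tau$. This proves statement 4.

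## 9. Strict inequalities

Assume one of the two additional hypotheses in Theorem B. We first find a block $\mathbf b$ of positive probability with the following property. For every choice of initial and final type, there are paths $y^+,y^-$ over $\mathbf b$, with these end types, such that
$$\ell(uy^+u')\ge e\,\ell(uy^-u')\quad\text{for all admissible }u,u'.\tag{15}$$
By Lemma 2, it suffices to make $\ell(y^+)/\ell(y^-)$ larger than a fixed constant.

If $a_1$ is unbounded, take a block of length $11$ and positive probability whose middle entry $a$ is large. By (9), the edges II → I with $m=\lfloor a/2\rfloor$ and $m=1$ have values of $\ell$ in ratio $\asymp a^2$. Extend both by the same five edges on each side, using (C).

If the golden mean lies in the support, every block of ones has positive probability. Apply (1), and the statements already proved, to the point mass at the golden mean. They give $\chi_-<\chi_+$ for that measure. So the ratio of the largest to the smallest value of $\ell$ over $L$ ones tends to infinity with $L$. Adding five ones on each side adjusts the end types at bounded cost. This is the only use of (1).

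For some $\delta>0$ and all large $k$, we can mark $n=\lfloor\delta k\rfloor$ disjoint occurrences of $\mathbf b$ in $a_1,\dots,a_k$. Partition $W_k$ by fixing the edges outside the marked blocks and the types at their ends. Each class is a product of $n$ sets, each with between $2$ and $M$ elements, where $M$ depends only on $\mathbf b$. By (11), $\mu$ is uniform on each class. Let $n_\pm(w)$ count the marked blocks in which $w$ uses $y^\pm$.

**$D<\tau$.** By (15), $\ell(w)\le\ell_k^{\max}e^{-n_-(w)}$. Summing over each class gives, for $s>0$,
$$Z_k(s)\le3q_k(\ell_k^{\max})^s\Big(1-\frac{1-e^{-s}}M\Big)^n.$$
Hence $P(\tau)<h-\tau\chi_-=0$.

**$\gamma<d$.** With $\mu$-probability tending to one, $n_+(w)\ge n/(2M)$ and $\ell(w)=e^{-\chi k+o(k)}$. By (15), $\ell_k^{\min}\le\ell(w)e^{-n_+(w)}$. So $\chi_+>\chi$.

**$d<D$.** Choose $w$ according to $\mu$. In the marked blocks, replace each $y^-$ by $y^+$ independently with probability $\varepsilon$. Let $w'$ be the resulting word and $\mu'$ its law. Then
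$$\frac{\mu'[w']}{\mu[w']}=(1+\varepsilon)^{n_+(w')}(1-\varepsilon)^{n_-(w')}.$$
Within each class, the logarithm of this ratio is a sum of $n$ independent bounded variables. Each has mean at most
$$\tfrac12\big[(1+\varepsilon)\log(1+\varepsilon)+(1-\varepsilon)\log(1-\varepsilon)\big]\le\varepsilon^2.$$
By Chebyshev's inequality and (15), with probability tending to one,
$$\mu'[w']\le\frac{e^{2\varepsilon^2n}}{q_k},\qquad \log\ell(w')\ge-\chi k+\frac{\varepsilon n}{2M}-o(k).$$
For large $k$, at least $\frac12q_ke^{-2\varepsilon^2n}$ words therefore satisfy the second inequality. Since $h=d\chi$,
$$P(d)\ge\delta\Big(\frac{d\,\varepsilon}{2M}-2\varepsilon^2\Big),$$
which is positive for small $\varepsilon$. So $d<D$. This completes the proof of Theorem B. ∎

The Gauss measure is ergodic and equivalent to Lebesgue measure. For it, $\log a_1$ is integrable and $a_1$ is not. The Corollary follows.
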